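\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
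\newcommand{\Proof}{\noindent\textbf{Proof.}\\}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ttr}{ttr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}

\begin{document}
\title{Brauer's counting formula for $p$-adic groups\\ in non-defining characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a reductive group over a non-archimedean local field whose residue field has characteristic $p$, and let $\ell\neq p$ be a prime. To an integral $\ell$-adic representation of $G$ and an element $s\in G$ of $\ell$-power order we attach a virtual mod-$\ell$ representation of the centralizer of $s$, and we prove Brauer's second main theorem for it. We then show that, after extension of scalars, these maps identify the Grothendieck group of integral representations, modulo unramified deformations that are trivial mod $\ell$, with the sum of the mod-$\ell$ Grothendieck groups of the centralizers. This gives a counting formula for the irreducible mod-$\ell$ representations with a given infinitesimal character. No assumption is made on $G$, on the local field, or on $\ell\neq p$.
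\end{abstract}

{
\renewcommand{\thefootnote}{}
\footnotetext{MSC2020: 22E50; 20C08, 20C20}
\footnotetext{Keywords: $p$-adic groups, $\ell$-modular representations, generalized decomposition numbers, Brauer homomorphism, cocenter}
}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be the group of $F$-points of a connected reductive group $\bG$ over a non-archimedean local field $F$ with residue characteristic $p$, and let $\ell\neq p$ be a prime. Fintzen (\cite{Fin}) obtained all irreducible cuspidal $\ov\bF_\ell$-representations of $G$ from Yu's construction when $\bG$ is tame and $p$ is odd and prime to the order of the Weyl group. Weissman has recently shown that these representations are compactly induced for every group (see \cite{Con}). Much less is known about the remaining irreducible representations. For applications to congruences one wants to know how many of them lie above a given point of the Bernstein center, and how they are related to representations in characteristic zero.

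For a block $B$ of a finite group, these questions are answered by Brauer's formula (\cite{Bra})
$$k(B)=\sum_{s}\sum_{b} l(b).$$
Here $k$ and $l$ count the irreducible representations in characteristic zero and $\ell$, the element $s$ runs over the classes of $\ell$-power order, and $b$ runs over the blocks of the centralizer of $s$ that correspond to $B$. The formula expresses that the matrix of generalized decomposition numbers is square and invertible.

In this paper we prove the corresponding statement for $G$. Let $C$ be an algebraically closed $\ell$-adic coefficient field, and let $\omega$ be an $\ov\bF_\ell$-point of the integral Bernstein center. Let $\cR_\omega(G)$ be the $C$-span of the irreducible integral representations above $\omega$. These come in continuous families, so we divide by the span $\cI_\omega(G)$ of the differences $i_P(\sigma\otimes\chi)-i_P(\sigma)$ of parabolically induced representations, where $\chi$ is unramified and congruent to $1$. We define generalized decomposition numbers $d(\pi;s,\tau)$, where $s\in G$ has $\ell$-power order and $\tau$ is an irreducible $\ov\bF_\ell$-representation of the centralizer $G_s$. They satisfy Brauer's second main theorem (Theorem \ref{Thm-second}). Our main result (Theorems \ref{Thm-exhaustion} and \ref{Thm-kernel}) is that only finitely many conjugacy classes of pairs $(s,\tau)$ lie above $\omega$, and that these numbers define an isomorphism
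\begin{equation}\label{eqn-main}
\cR_\omega(G)/\cI_\omega(G)\ \xrightarrow{\ \sim\ }\ \bigoplus_{(s,\tau)\text{ above }\omega} C\cdot(s,\tau).
\end{equation}

Comparing dimensions gives Brauer's formula for $G$. If $\ell$ is prime to the order of the Weyl group, the formula can be inverted, and it then expresses the number of irreducible $\ov\bF_\ell$-representations above $\omega$ through numbers attached to representations in characteristic zero. The component $s=1$ of \eqref{eqn-main} shows that every irreducible $\ov\bF_\ell$-representation is a rational combination of reductions. These consequences are collected in Section \ref{Section-counting}. Our results concern Grothendieck groups after extension of scalars. As for finite groups, they do not provide a canonical parametrization of the irreducible representations.

The irreducible mod-$\ell$ representations were classified for $\GL_n$ by Vign\'eras (\cite{Vig96,Vig98}) and for its inner forms by M\'inguez and S\'echerre (\cite{MS}). Droschl (\cite{Dro}) studies lifts for classical groups at banal primes, and Dat and Fintzen (\cite{DF}) reduce blocks of tame groups to depth zero. For general groups the closest work is that of Ciubotaru and He (\cite{CH17,CH}) and of He (\cite{He26}) on the cocenter. He determines the kernel of the mod-$\ell$ trace map, using idempotent classes and finiteness over the center as we do. The left-hand side of \eqref{eqn-main} is a local version of the rigid quotient of \cite{CH17}. Brauer characters of $p$-adic groups were introduced by Vign\'eras and Dat (\cite{Dat12}, see also \cite{Tsa}). The Brauer homomorphism for Hecke algebras is due to Treumann and Venkatesh (\cite{TV}), for automorphisms of order $\ell$. It was applied to Bernstein centers by Feng (\cite{Fen}), and the associated Tate cohomology is studied by Cotner and Feng (\cite{Cot,CF}).

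Our definition of $d(\pi;s,\tau)$ and the proof of the second main theorem adapt the arguments of Green (\cite{Gre}) and Puig (\cite{Pui}) for finite groups. This is made possible by the finiteness theorem of Dat, Helm, Kurinczuk and Moss (\cite{DHKM}). The isomorphism \eqref{eqn-main} needs a different argument. For a finite group it follows by viewing both sides as class functions. For $G$, non-compact elements are needed to separate the members of a family, and such elements have no $\ell$-part in general. We show that $\ell$-parts exist after raising to a fixed power of $\ell$, and we lift mod-$\ell$ characters to invariant distributions on the resulting open sets (Section \ref{Section-characters}). Idempotents are unchanged by this power map. This allows us to prove that certain classes in the completed cocenter are linearly independent, and Kazhdan's density theorem then gives surjectivity (Section \ref{Section-exhaustion}). Injectivity is proved by induction over Levi subgroups (Section \ref{Section-kernel}).

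\medskip
\textbf{Conventions and notation.}
The field $F$ may have any characteristic. We write $q$ for the order of its residue field, fix a uniformizer $\varpi$, and normalize the valuation by $\val(\varpi)=1$. All representations are smooth.

We put $R=\ov\bF_\ell$ and write $W$ for the Witt vectors of $R$. We let $C$ be an algebraic closure of $W[1/\ell]$, with valuation ring $\ov W$ and maximal ideal $\fp$. The field $C$ is isomorphic to $\bC$, so results on complex representations apply to it. The letter $\cO$ denotes the ring of integers of a sufficiently large finite extension of $W[1/\ell]$ in $C$. We fix $\sqrt q\in C$ and write $i_P$ and $r_P$ for normalized parabolic induction and restriction. For a Levi subgroup $M$, we write $M^0$ for the subgroup generated by its compact subgroups and $A_M$ for its maximal split central torus.

Let $x$ be an endomorphism of a finite-dimensional $R$-vector space $V$. We denote by $\ttr(x\,|\,V)\in W$ the sum of the Teichm\"uller lifts of its eigenvalues. If $V$ is a $C$-vector space and the eigenvalues lie in $\ov W$, we use the same notation after first reducing them modulo $\fp$.

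For a unimodular closed subgroup $H\subset G$ and a $\bZ[1/p]$-algebra $\Lambda$, we write $\cH(H,\Lambda)$ for the algebra of smooth compactly supported $\Lambda$-valued measures on $H$. The letters $K$ and $J$ always denote compact open pro-$p$ subgroups. We write $e_K$ for the Haar probability measure on $K$ and $\delta_g$ for the Dirac measure at $g$. We put $\cH=\cH(G,W)$ and $\cH_K=e_K\cH e_K$. The cocenter $\ov\cH=\cH/[\cH,\cH]$ is also the module of coinvariants of $\cH$ under conjugation.

An \textit{$\ell$-element} is an element of $\ell$-power order, the identity included. We fix a set $S$ of representatives for the conjugacy classes of $\ell$-elements of $G$. For an $\ell$-element $s$, we write $G_s$ for its centralizer, $K_s=K\cap G_s$, and $\cH^s$ for the elements of $\cH$ fixed under conjugation by $s$. The group $G_s$ consists of the $F$-points of a reductive group that need not be connected. An element of $G$ is \textit{compact} if it lies in a compact subgroup, and it is a \textit{pro-$p$ element} if it lies in a pro-$p$ subgroup.

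\section{Construction of generalized decomposition numbers}\label{Section-construction}

In this section we define the numbers $d(\pi;s,\tau)$ and relate them to characters.

\subsection{The center and integral representations}\label{Section-center}

Let $\fZ$ be the center of the category of smooth $W[G]$-modules. The decomposition by depth (\cite[Appendix A]{Dat09}) provides orthogonal idempotents $\eps\in\fZ$ with $\cH=\bigoplus_\eps\eps\cH$. For each $\eps$ and all sufficiently small $K$ we have $\eps\cH=\cH\eps e_K\cH$. For such $K$, the ring $\eps\fZ$ is the center of $\eps\cH_K$, and $\eps\cH_K$ maps onto $\eps\ov\cH$. We use the following results of \cite[Theorems 1.1 and 1.2, Corollary 1.5]{DHKM}.
\begin{enumerate}[label=(\roman*)]
\item The ring $\eps\fZ$ is a finitely generated $W$-algebra.
\item If $V$ is a finitely generated smooth $W[G]$-module, then $\eps V^K$ is a finitely generated $\eps\fZ$-module. In particular, $\eps\cH_K$ and $\eps\ov\cH$ are finitely generated $\eps\fZ$-modules.
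\item Jacquet functors preserve admissibility of smooth $\cO[G]$-modules.
\end{enumerate}

A $C$-representation of finite length is \textit{integral} if it has the form $\cV\otimes_\cO C$ for a smooth $\cO[G]$-module $\cV$ such that every $\cV^K$ is free of finite rank. Integrality is preserved by subquotients, by $i_P$, and, by (iii), by $r_P$. Hence an irreducible representation is integral if and only if its supercuspidal support is. In particular, for irreducible $\sigma$, either $\sigma$ and all constituents of $i_P(\sigma)$ are integral, or none of them is. By (i) and (ii), an irreducible representation is integral if and only if $\fZ$ acts on it through a character with values in $\ov W$.

An \textit{infinitesimal character} is a $W$-algebra homomorphism $\omega:\fZ\to R$ with $\omega(\eps)=1$ for one of the idempotents $\eps$. An irreducible $R$-representation \textit{lies above} $\omega$ if $\fZ$ acts on it through $\omega$. An irreducible integral representation lies above $\omega$ if $\fZ$ acts on it through a lift of $\omega$. We let $\cR(G)$ be the $C$-vector space with basis the classes of irreducible integral representations, so that $\cR(G)=\bigoplus_\omega\cR_\omega(G)$. Once $\omega$ is fixed, we put $Z=\eps\fZ$ and $\fm=\ker(\omega|_Z)$, and a hat denotes $\fm$-adic completion.

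\subsection{The Brauer homomorphism}

Let $s$ be an $\ell$-element.

\begin{Lemma}\label{Lemma-coprime}
Let $U\subset G$ be a compact pro-$p$ subgroup normalized by $s$. Every coset $gU$ that is stable under conjugation by $s$ meets $G_s$. Every $\ell$-element of $sU$ is $U$-conjugate to $s$.
\end{Lemma}
\Proof
For every $s$-stable open subgroup $U'\subset U$, the set $gU/U'$ has $p$-power order, so $s$ has a fixed point on it. The first claim follows by compactness. The second follows from Sylow's theorem in $\langle s\rangle\ltimes U$. \qed

\medskip
For $y\in\cH^{s^\ell}$ we put $\Tr_s(y)=\sum_{i=0}^{\ell-1}\delta_s^iy\delta_s^{-i}$. For $s$ of order $\ell$, the homomorphism in the next lemma is the one of \cite{TV}.

\begin{Lemma}\label{Lemma-Brauer}
There is a surjective $W$-algebra homomorphism $\Br_s:\cH^s\to\cH(G_s,R)$ such that
$$\Br_s(x)=\sum_{h\in G_s/K_s}\big(x(hK)\bmod\ell\big)\,\delta_he_{K_s}$$
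whenever $K$ is normalized by $s$ and $xe_K=x$. Its kernel is $\Tr_s(\cH^{s^\ell})$.
\end{Lemma}
\Proof
By Lemma \ref{Lemma-coprime}, the fixed points of $s$ acting by conjugation on $G/K$ form the set $G_s/K_s$. All other orbits have cardinality divisible by $\ell$. For the same reason $[K:K']\equiv[K_s:K'_s] \bmod \ell$ if $K'\subset K$ is $s$-stable, so the formula does not depend on $K$.

If $x,y\in\cH^s_K$ and $h\in G_s$, then $(xy)(hK)=\sum_{g\in G/K}x(gK)\,y(g^{-1}hK)$. The summand is constant on $s$-orbits, so modulo $\ell$ only $G_s/K_s$ contributes. Thus $\Br_s$ is multiplicative. It is surjective because $\Br_s(\delta_he_K)=\delta_he_{K_s}$ for $h\in G_s$.

We have $\Tr_s(y)(hK)=\ell\, y(hK)$ for $h\in G_s$, so $\Tr_s(y)$ lies in the kernel. Conversely, an element of the kernel is a combination of elements $\ell\delta_he_K=\Tr_s(\delta_he_K)$ and of sums over non-trivial $s$-orbits in $G/K$. Such an orbit is a union of $\ell$ orbits of $s^\ell$ that are permuted cyclically by $s$, so its sum lies in the image of $\Tr_s$. \qed

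\medskip
Let $\tau$ be an irreducible $R$-representation of $G_s$, and let $K$ be $s$-stable with $\tau^{K_s}\neq0$. Through $\Br_s$, the space $\tau^{K_s}$ is a simple $\cH_K^s$-module. By (i) and (ii) it is finite-dimensional, so $\tau$ is admissible. Moreover, $\fZ$ acts on it through an infinitesimal character $\omega_{s,\tau}$, which does not depend on $K$. We say that $(s,\tau)$ \textit{lies above} $\omega_{s,\tau}$. We write $\cP(\omega)$ for the set of pairs $(s,\tau)$ above $\omega$, with $s\in S$ and $\tau$ taken up to isomorphism.

\subsection{The construction and the second main theorem}

Let $\pi=\cV\otimes_\cO C$ be integral, and let $K$ be normalized by $s$. For a root of unity $\zeta$, we write $\cV^K_\zeta$ and $\pi^K_\zeta$ for the $\zeta$-eigenspaces of $s$ in $\cV^K$ and $\pi^K$. They are modules over $\cH^s_K$.

\begin{Def}
Choose $K$ with $\tau^{K_s}\neq0$. The \textit{generalized decomposition number} is
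$$d(\pi;s,\tau)=\sum_\zeta\zeta\cdot\big[\cV^K_\zeta\otimes_\cO R:\tau^{K_s}\big],$$
where the brackets denote Jordan--H\"older multiplicities of $\cH^s_K$-modules.
\end{Def}

This cyclotomic integer does not depend on $\cV$, by the Brauer--Nesbitt theorem. It does not depend on $K$ either. Indeed, for $K'\subset K$, multiplication by $e_K$ is exact on $\cH^s_{K'}$-modules, and it sends the simple modules that it does not kill to pairwise distinct simple modules. We extend $d(\,\cdot\,;s,\tau)$ linearly to $\cR(G)$. For $s=1$ it is the multiplicity of $\tau$ in the reduction of $\pi$.

Fix $\omega$ and put $A=\eps\cH_K$. The ring $\wh{A^s}$ is finite over the complete local ring $\wh Z$, so it is semiperfect. Its simple modules are the simple $\cH_K^s$-modules on which $\fZ$ acts through $\omega$. For such a module $T$, we choose a primitive idempotent $e_T\in\wh{A^s}$ that has rank one on $T$ and kills the other simple modules. If $T=\tau^{K_s}$, we write $e_{s,\tau}$ for $e_T$.

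If $\pi$ is irreducible and lies above $\omega$, then $\cV^K$ is an $\wh A$-module, and the rank of $e_T\cV_\zeta^K$ is $[\cV^K_\zeta\otimes R:T]$. Therefore
\begin{equation}\label{eqn-Puig}
\sum_\zeta\zeta\cdot\big[\cV^K_\zeta\otimes R:T\big]=\tr(\delta_se_T\,|\,\pi^K),
\qquad\text{and in particular}\qquad
d(\pi;s,\tau)=\tr(\delta_se_{s,\tau}\,|\,\pi^K).
\end{equation}

\begin{Thm}\label{Thm-second}
Let $\pi$ be an irreducible integral representation above $\omega$, let $s$ be an $\ell$-element, and let $K$ be normalized by $s$. Then $d(\pi;s,\tau)=0$ unless $(s,\tau)$ lies above $\omega$, and for all $x\in\cH^s_K$ we have
\begin{equation}\label{eqn-second}
\sum_\zeta\zeta\cdot\ttr(x\,|\,\pi^K_\zeta)=\sum_\tau d(\pi;s,\tau)\,\ttr(\Br_s(x)\,|\,\tau^{K_s}).
\end{equation}
In particular, if $u\in G_s$ normalizes $K$ and lies in a compact group of pro-order prime to $\ell$, then
\begin{equation}\label{eqn-second-compact}
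\tr(su\,|\,\pi^K)=\sum_\tau d(\pi;s,\tau)\,\ttr(u\,|\,\tau^{K_s}).
\end{equation}
\end{Thm}
\Proof
The first claim holds because $\fZ$ acts on $\cV\otimes R$ through $\omega$. By \eqref{eqn-Puig}, the left-hand side of \eqref{eqn-second} equals $\sum_T\tr(\delta_se_T\,|\,\pi^K)\ttr(x\,|\,T)$. The simple modules $T$ killed by the kernel of $\Br_s$ are exactly those of the form $\tau^{K_s}$. So it suffices to show that $\tr(\delta_se_T\,|\,\pi^K)=0$ for every other $T$.

For such a $T$, the ideal $\Tr_s(\wh{A^{s^\ell}})$ of $\wh{A^s}$ acts non-trivially on $T$, by Lemma \ref{Lemma-Brauer}. As $\wh{A^s}e_T$ is the projective cover of $T$, this ideal contains $e_T$. We can thus write $e_T=\Tr_s(y)$ with $y=e_Tye_T$. Let $\zeta$ be a root of unity, and let $X$ be the kernel of $s^\ell-\zeta^\ell$ on $e_T\cV^K$. Then $y$ preserves $X$, and on $X$ the operator $t=\zeta^{-1}s$ satisfies $t^\ell=1$ and $\sum_{i=0}^{\ell-1}t^iyt^{-i}=1$. By Higman's criterion, $X$ is projective over the local ring $\cO[\bZ/\ell]$, hence free. So $t$, and therefore $s$, has trace zero on $X$. Summing over the eigenvalues of $s^\ell$ proves \eqref{eqn-second}.

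Equation \eqref{eqn-second-compact} is the case $x=\delta_ue_K$, since $u$ acts on $\pi^K$ with order prime to $\ell$. \qed

\begin{Rem}
By Theorem \ref{Thm-exhaustion} below, the sums run over a finite set that is independent of $K$. If $su$ is regular semisimple and $K$ is small, then the left-hand side of \eqref{eqn-second-compact} is the value of the Harish-Chandra character of $\pi$ at $su$, and the right-hand side is a combination of Brauer characters at $u$. This is the classical form of the second main theorem.
\end{Rem}

\section{Brauer characters on non-compact elements}\label{Section-characters}

\begin{Thm}\label{Thm-distribution}
There is an integer $m\geq0$ with the following property. For every $s\in S$ and every irreducible $R$-representation $\tau$ of $G_s$, there is a $W$-linear map $\cD_{s,\tau}:\ov\cH\to W$ such that, for all $s'\in S$ and $x\in\cH^{s'}$,
$$\cD_{s,\tau}(\delta_{s'}x^{\ell^m})\bmod\ell=
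\begin{cases}\tr\tau\big(\Br_s(x)^{\ell^m}\big)&\text{if }s'=s,\\ 0&\text{if }s'\neq s.\end{cases}$$
\end{Thm}

We need these maps to take values in $W$, so that they kill any torsion in $\ov\cH$. Their construction combines Brauer characters with the descent to Levi subgroups of Deligne (\cite{Del}) and Casselman (\cite{Cas}). A version of this descent for cocenters is due to He (\cite{He19}).

Fix a closed embedding $\bG\subset\GL(E)$. For $g\in G$, let $E=\bigoplus_{a\in\bQ}E_a$ be the $g$-stable decomposition in which all eigenvalues of $g$ on $E_a$ have valuation $a$. The numbers $a$ with $E_a\neq0$ are the \textit{slopes} of $g$. Such a decomposition exists in every algebraic representation of $\bG$, functorially and compatibly with tensor products. It therefore comes from a rational cocharacter $\nu=\nu_g$ of $\bG$.

If $n$ is a common denominator of the slopes, we write $\varpi^{n\nu}\in G$ for the element that acts on $E_a$ by $\varpi^{na}$. Then $g^n\varpi^{-n\nu}$ is compact. We call $g$ \textit{decomposable} if $n$ can be chosen prime to $\ell$. We call $g$ \textit{$\ell$-regular} if $n$ can be chosen prime to $\ell$ and such that $g^n\varpi^{-n\nu}$ is a pro-$p$ element.

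\begin{Lemma}\label{Lemma-decomposition}
\begin{enumerate}[label=(\alph*)]
\item The set of decomposable elements is open and closed in $G$.
\item An element $g$ is decomposable if and only if $g=su=us$ for an $\ell$-element $s$ and an $\ell$-regular element $u$. In this case $s$ and $u$ are unique, and $\nu_u=\nu_g$.
\item There is an integer $m$ such that $g^{\ell^m}$ is $\ell$-regular for all $g\in G$.
\end{enumerate}
\end{Lemma}
\Proof
Part (a) holds because the Newton polygon of the characteristic polynomial is locally constant.

If $g=su$ as in (b), then $\nu_g=\nu_u$, so $g$ is decomposable. For all sufficiently divisible $n$ prime to $\ell$, the element $s^n$ is the $\ell$-part of the compact element $g^n\varpi^{-n\nu}$. This determines $s$. Conversely, let $g$ be decomposable, and let $n$ be a common denominator prime to $\ell$. Let $s$ be the power of the $\ell$-part of $g^n\varpi^{-n\nu}$ whose $n$-th power is that $\ell$-part. Then $s$ commutes with $g$, and $s^{-1}g$ is $\ell$-regular.

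For (c), put $e=(\dim E)!$ and $b=|\GL_{\dim E}(\bF_q)|$. For every $g$, the integer $e$ is a common denominator of the slopes, and $(g^e\varpi^{-e\nu})^b$ is a pro-$p$ element. So we may take for $\ell^m$ the $\ell$-part of $eb$. \qed

\medskip
We call $s$ the \textit{$\ell$-part} of $g$. Let $g=su$ be decomposable, and let $M$ be the centralizer of $\nu$ in $G$. Let $N^+$ be the group of $h\in G$ with $(h-1)E_a\subset\bigoplus_{b>a}E_b$ for all $a$, and define $N^-$ in the same way with $b<a$. Put $L=M\cap G_s$.

An additive norm $w:E\to\bR\cup\{\infty\}$ is \textit{adapted to $g$} if the sum $\bigoplus E_a$ is orthogonal for $w$ and $w(gv)=w(v)+a$ for all $v\in E_a$. Adapted norms exist: on $E_a$ one can take $w(v)=\inf_{j\in\bZ}(w_0(g^jv)-ja)$ for any norm $w_0$. The element $s$ is an isometry of $w$, because it lies in the closed group generated by $g^n\varpi^{-n\nu}$.

We also write $w$ for the induced norm on $\End(E)$. For $r>0$ we put
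$$K(r)=\{h\in G\mid w(h-1)\geq r\},\qquad M(r)=K(r)\cap M,\qquad N^\pm(r)=K(r)\cap N^\pm,$$
and we say that the groups $K(r)$ are \textit{adapted to $g$}. They are pro-$p$, they are normalized by all isometries in $G$, and they form a neighborhood basis of $1$. We have a unique factorization $K(r)=N^+(r)M(r)N^-(r)$. For $\GL(E)$ this is Gaussian elimination, and the factors of an element of $G$ lie in $G$ by \cite[Proposition 2.1.8]{CGP}. By uniqueness, the factorization restricts to $K(r)\cap G_s$.

The elements $g$ and $u$ normalize $M(r)$. If $c>0$ is at most the smallest difference between two distinct slopes, then for all $g'\in gM(r)$ and $t>0$ we have
\begin{equation}\label{eqn-contract}
g'N^+(t)g'^{-1}\subset N^+(t+c)\qquad\text{and}\qquad g'^{-1}N^-(t)g'\subset N^-(t+c).
\end{equation}
Every $g'\in gM(r)$ satisfies $\nu_{g'}=\nu$, and $w$ is adapted to $g'$. Finally, let $J\subset L$ be a pro-$p$ subgroup normalized by $u$. Then all elements of $uJ$ are $\ell$-regular with cocharacter $\nu$, because $(uJ)^n\varpi^{-n\nu}\subset u^n\varpi^{-n\nu}J$.

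\begin{Lemma}\label{Lemma-conjugation}
Let $K=K(r)$ be adapted to $g=su$, and let $H$ be $G$ or $G_s$. Then every element of $g(K\cap H)$ is conjugate under $K\cap H$ to an element of $g(K\cap L)$. In particular, $w$ is adapted to every element of $gK$.
\end{Lemma}
\Proof
In this paragraph all groups are intersected with $H$. Let $t\geq r$ and $h\in gM(r)K(t)$. Write $h=g'n^+n^-$ with $g'\in gM(r)$ and $n^\pm\in N^\pm(t)$. Conjugating $h$ by $n^-$ gives
$$n^-g'n^+=\Big(n^-\,(g'n^+g'^{-1})\,(n^-)^{-1}\Big)\cdot g'\cdot\Big(g'^{-1}n^-g'\Big).$$
By \eqref{eqn-contract}, both outer factors lie in $K(t+c)$. So $h$ is $K$-conjugate to an element of $gM(r)K(t+c)$. By induction and compactness, every element of $gK$ is $K$-conjugate to an element of $gM(r)$. This proves the lemma for $H=G_s$.

Now let $H=G$ and $h\in gM(r)$, and let $s'$ be the $\ell$-part of $h$. The compact elements $h^n\varpi^{-n\nu}$ and $g^n\varpi^{-n\nu}$ normalize $M(r)$ and agree modulo $M(r)$. The same is then true of their $\ell$-parts, so $s'\in sM(r)$. By Lemma \ref{Lemma-coprime}, we may conjugate $h$ by $M(r)$ to achieve $s'=s$. Then $h\in gM(r)\cap G_s=g(K\cap L)$. The last claim follows because $K$ preserves $w$. \qed

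\medskip
The next lemma is Jacquet's lemma. We include the proof because $G_s$ may be disconnected.

\begin{Lemma}\label{Lemma-Jacquet}
In the setting of Lemma \ref{Lemma-conjugation}, put $J=K\cap H$ and $N=N^+\cap H$. Let $V$ be an admissible representation of $H$ over $R$ or $C$, with $N$-coinvariants $V_N$. Then the map $V^J\to(V_N)^{J\cap M}$ is surjective, it intertwines $e_J\delta_ue_J$ with $u$, and $e_J\delta_ue_J$ is nilpotent on its kernel.
\end{Lemma}
\Proof
If a vector $v$ is fixed by $J\cap M$ and $J\cap N^-$, then $e_Jv=e_{J\cap N}v$, and this vector has the same image in $V_N$ as $v$. For $v\in V^J$ we obtain
$$(e_J\delta_ue_J)^jv=e_{J\cap N}u^jv=u^je_{u^{-j}(J\cap N)u^j}v.$$
This proves the second claim. It also proves the third, since the groups $u^{-j}(J\cap N)u^j$ exhaust $N$.

A vector $\ov v\in(V_N)^{J\cap M}$ has a lift $v$ fixed by $J\cap M$. For large $j$, the vector $u^jv$ is also fixed by $J\cap N^-$, so $u^j\ov v$ lies in the image of $V^J$. That image is finite-dimensional and $u$-stable, so $u$ acts bijectively on it. Hence it contains $\ov v$. \qed

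\begin{Lemma}\label{Lemma-lift}
Let $s\in S$, and let $\tau$ be an irreducible $R$-representation of $G_s$. There is a $W$-linear map $\cD_{s,\tau}:\ov\cH\to W$ with the following property. If $s'\in S$, if $u\in G_{s'}$ is $\ell$-regular, and if $K$ is adapted to $s'u$, then
$$\cD_{s,\tau}(\delta_{s'u}e_K)=
\begin{cases}\ttr(e_{K_s}\delta_ue_{K_s}\,|\,\tau^{K_s})&\text{if }s'=s,\\ 0&\text{if }s'\neq s.\end{cases}$$
\end{Lemma}
\Proof
Let $\nu$ be the cocharacter of an $\ell$-regular element of $G_s$, and let $M$, $N^+$ and $L$ be as above. Let $Y\subset L$ be the set of decomposable elements with $\ell$-part $s$ and cocharacter $\nu$. It is open in $L$ and stable under conjugation by $L$. By Lemma \ref{Lemma-Jacquet}, the representation $\sigma=\tau_{N^+\cap G_s}$ of $L$ is admissible.

We first claim that there is a $W$-valued distribution $D$ on $Y$ such that
$$D(\delta_{su}e_J)=\ttr(u\,|\,\sigma^J)$$
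for all $su\in Y$ and all $J\subset L$ normalized by $u$. A power of $u$ is the product of a central element of $L$ and a compact element. Hence the open normal subgroups $J'\subset J$ that are normalized by $u$ form a neighborhood basis of $1$ in $L$. Each of them is normalized by all of $uJ$. It is therefore enough to check that
\begin{equation}\label{eqn-average}
\ttr(u\,|\,\sigma^J)=[J:J']^{-1}\sum_{x\in J/J'}\ttr(ux\,|\,\sigma^{J'}).
\end{equation}
Choose $n$ prime to $\ell$ such that $u^n\varpi^{-n\nu}$ is a pro-$p$ element. Since $R=\ov\bF_\ell$, the group generated by $u$, $J$ and $\varpi^{n\nu}$ acts on $\sigma^{J'}$ through a finite group. The quotient of this finite group by the central subgroup generated by $\varpi^{n\nu}$ has order prime to $\ell$. So its Sylow $\ell$-subgroup is central and acts trivially on the semisimplification of $\sigma^{J'}$. This semisimplification is thus a representation of a group of order prime to $\ell$, and it lifts to $W$. Equation \eqref{eqn-average} is the usual formula for the trace of $u$ on the $J$-fixed vectors of the lift. This proves the claim. By its definition, $D$ is invariant under conjugation by $L$.

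Let $\Omega$ be the set of $G$-conjugates of elements of $Y$. If $K$ is adapted to $y\in Y$, then by Lemma \ref{Lemma-conjugation} the set of $K$-conjugates of $y(K\cap L)$ is $KyK$. So the conjugation map $G\times Y\to G$ is open. If $gYg^{-1}$ meets $Y$, then $g$ centralizes $s$ and $\nu$, so $g\in L$. It follows that $\Omega$ is open and that $gyg^{-1}\mapsto gL$ is a continuous map $\Omega\to G/L$, whose fiber over the base point is $Y$.

Both $G$ and $L$ are unimodular. We choose Haar measures that give open pro-$p$ subgroups volumes in $p^\bZ$, and we use them to identify smooth measures with functions. The quotient measure on $G/L$ takes values in $\bZ[1/p]$. For $f\in C_c^\infty(\Omega,W)$ we put
$$\cD^\nu(f)=\Delta\int_{G/L}D\big(y\mapsto f(gyg^{-1})\big)\,dg,\qquad\text{where }\Delta=[N^+(r):yN^+(r)y^{-1}].$$
Here $\Delta$ is the inverse of the modulus of any $y\in Y$ on $N^+$. It is a power of $p$ that depends only on $\nu$. The integrand is well defined, locally constant and compactly supported. Thus $\cD^\nu$ is a $W$-valued invariant distribution on $\Omega$.

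Let $f$ be the characteristic function of $KyK$, where $K$ is adapted to $y=su\in Y$. The integrand is then supported on $KL/L$, which has volume $\vol(K)/\vol(K\cap L)$. We have $KyK\cap Y=y(K\cap L)$ and $\vol(KyK)=\Delta\vol(K)$. Hence, using Lemma \ref{Lemma-Jacquet} for the last step,
$$\cD^\nu(e_K\delta_ye_K)=D(\delta_ye_{K\cap L})=\ttr(u\,|\,\sigma^{K\cap L})=\ttr(e_{K_s}\delta_ue_{K_s}\,|\,\tau^{K_s}).$$

As $(s,\nu)$ runs through all conjugacy classes of such pairs, the open sets $\Omega$ partition the set of decomposable elements, which is closed. Any union of these sets is therefore open and closed in $G$. We define $\cD_{s,\tau}$ to be $\cD^\nu$ on each set $\Omega$ attached to our fixed $s$, and zero elsewhere. The lemma follows, since $\delta_ye_K$ and $e_K\delta_ye_K$ have the same class in $\ov\cH$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{Thm-distribution}.}\\
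Take $m$ from Lemma \ref{Lemma-decomposition} and $\cD_{s,\tau}$ from Lemma \ref{Lemma-lift}. Consider the map $x\mapsto\cD_{s,\tau}(\delta_{s'}x)\bmod\ell$ on $\cH^{s'}$. It kills commutators, because $\delta_{s'}$ commutes with $\cH^{s'}$. It also kills the kernel of $\Br_{s'}$, because $\delta_{s'}\Tr_{s'}(y)$ and $\ell\delta_{s'}y$ have the same class in $\ov\cH$. So it defines a linear form $\theta_1$ on the cocenter of $\cH(G_{s'},R)$. Put $\theta_2=\tr\tau$ if $s'=s$, and $\theta_2=0$ otherwise. We have to show that $\theta_1$ and $\theta_2$ agree on $\ell^m$-th powers.

Let $U$ be the set of $\ell$-regular elements of $G_{s'}$. By Lemma \ref{Lemma-lift}, the two forms agree on $\delta_ue_{K_{s'}}$ whenever $u\in U$ and $K$ is adapted to $s'u$. By Lemma \ref{Lemma-conjugation}, the coset $uK_{s'}$ lies in $U$, and one and the same norm is adapted to all elements of $s'uK_{s'}$. Hence $U$ is open, and every compact open subset of $U$ is a finite disjoint union of such cosets. So $\theta_1$ and $\theta_2$ agree on all measures supported in $U$.

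Let $y\in\cH(G_{s'},R)$, and write $y=\sum_ia_i\delta_{g_i}e_J$ with $a_i\neq0$. The support of $y$ is compact, $U$ is open, and $U$ contains all $\ell^m$-th powers. So for $J$ small enough, all the product sets $(g_iJ)^{\ell^m}$ lie in $U$. In characteristic $\ell$, the $\ell$-th power map induces an additive map on the cocenter. Thus $y^{\ell^m}$ has the same class as $\sum_ia_i^{\ell^m}(\delta_{g_i}e_J)^{\ell^m}$, which is supported in $U$. \qed

\section{Finiteness and exhaustion}\label{Section-exhaustion}

\begin{Thm}\label{Thm-exhaustion}
For every infinitesimal character $\omega$, the set $\cP(\omega)$ is finite, and the map
$$d_\omega:\cR_\omega(G)\to C^{\cP(\omega)},\qquad\pi\mapsto\big(d(\pi;s,\tau)\big)_{(s,\tau)},$$
is surjective.
\end{Thm}

We fix $\omega$ and put $X=\eps\ov\cH$, which is a finitely generated $Z$-module. If $\pi$ is irreducible and lies above $\omega$, then $\tr\pi$ extends by continuity to $\wh X$. We first prove a local form of Kazhdan's density theorem.

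\begin{Lemma}\label{Lemma-density}
Let $y\in\wh X\otimes_WC$. If $\tr\pi(y)=0$ for all irreducible integral representations $\pi$ above $\omega$, then $y=0$.
\end{Lemma}
\Proof
Over $C$, the idempotent $\eps$ involves only finitely many Bernstein components. By \cite[\S3.1]{BDK}, there are therefore finitely many parabolic subgroups $P_i$, with Levi factors $M_i$ and irreducible representations $\sigma_i$ of $M_i$, such that the representations $i_{P_i}(\sigma_i\otimes\chi)$ with $\chi$ unramified span the Grothendieck group of these components. Their traces define a map
$$X\otimes_WC\to\bigoplus_iC[M_i/M_i^0].$$
The center acts on the $i$-th family through a homomorphism $Z\to C[M_i/M_i^0]$ (\cite{Ber}), and the map is $Z$-linear. The density theorem says that an element of the complex cocenter vanishes if its trace on every irreducible representation is zero (\cite{Kaz}, and \cite[Part II]{HL} for arbitrary $F$). So the map is injective.

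As $Z$ and $X$ are finitely generated, these maps are defined over a finite extension $C'$ of $W[1/\ell]$. We may assume that $y\in\wh X\otimes_WC'$. Since $\wh Z$ is flat over $Z$, we obtain an injection
$$\wh X\otimes_WC'\to\bigoplus_iB_i,\qquad B_i=C'[M_i/M_i^0]\otimes_Z\wh Z.$$
The ring $Z$ is excellent, so $Z\to\wh Z$ is a regular homomorphism, and $B_i$ is reduced. Moreover, $B_i$ is of finite type over $\wh Z[1/\ell]$. The ring $\wh Z$ is a quotient of a power series ring over $W$. Hence $\wh Z[1/\ell]$ is a Jacobson ring whose residue fields at maximal ideals are finite over $W[1/\ell]$, and every $W$-algebra homomorphism $\wh Z\to C$ is a local homomorphism to $\ov W$.

If $y\neq0$, its image is therefore non-zero at some $C$-point of some $B_i$. Such a point is an unramified character $\chi$ for which all constituents of $i_{P_i}(\sigma_i\otimes\chi)$ lie above $\omega$. The value of $y$ at this point is its trace on that representation. This contradicts our assumption. \qed

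\medskip
\noindent\textbf{Proof of Theorem \ref{Thm-exhaustion}.}\\
Let $X_0$ be the quotient of $X$ by its $W$-torsion, and put $B=X_0/\ell X_0$. Each map $\cD_{s,\tau}$ takes values in $W$, so it induces a linear form $\ov\cD_{s,\tau}:B\to R$.

Let $Z'\subset Z/\ell Z$ be the ring of $\ell^m$-th powers. It is a finitely generated $R$-algebra over which $Z/\ell Z$ is finite. Let $\fm'$ be the kernel of $\omega$ on $Z'$. Then $\fm$ is the only prime above $\fm'$, so the $\fm$-adic and $\fm'$-adic topologies on $B$ agree.

Let $B'\subset B$ be the $R$-span of the classes $\delta_sx^{\ell^m}$ with $s\in S$ and $x\in\eps\cH^s$. For $z\in Z$ we have $z^{\ell^m}\delta_sx^{\ell^m}=\delta_s(zx)^{\ell^m}$. Hence $B'$ is a $Z'$-submodule of $B$, and it is finitely generated. The same identity and Theorem \ref{Thm-distribution} show that, for $(s,\tau)\in\cP(\omega)$, the restriction of $\ov\cD_{s,\tau}$ to $B'$ factors through the finite-dimensional space $B'/\fm'B'$. In particular, it extends continuously to the $\fm'$-adic completion $\wh{B'}$. By exactness of completion, $\wh{B'}$ is a subspace of $\wh B$.

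For each $(s,\tau)\in\cP(\omega)$, choose $K$ and $e_{s,\tau}$ as in \eqref{eqn-Puig}, and let $y_{s,\tau}\in\wh X$ be the class of $\delta_se_{s,\tau}$. Write $e_{s,\tau}=\lim x_j$ with $x_j\in\eps\cH^s_K$. As $e_{s,\tau}$ is idempotent, we also have $e_{s,\tau}=\lim x_j^{\ell^m}$. So the image of $y_{s,\tau}$ in $\wh B$ lies in the closed subspace $\wh{B'}$. Passing to the limit in Theorem \ref{Thm-distribution}, we obtain for all $(s',\tau')\in\cP(\omega)$ that
$$\ov\cD_{s',\tau'}(y_{s,\tau})=\begin{cases}1&\text{if }(s',\tau')=(s,\tau),\\0&\text{otherwise.}\end{cases}$$
Thus the images of the $y_{s,\tau}$ in $B'/\fm'B'$ are linearly independent, and $\cP(\omega)$ is finite.

Their images in $\wh{B'}\subset\wh B=\wh{X_0}/\ell\wh{X_0}$ are linearly independent as well. The module $\wh{X_0}$ has no $\ell$-torsion, by flatness. So their images in $\wh{X_0}$ are linearly independent over $W$, and the $y_{s,\tau}$ are linearly independent in $\wh X\otimes_WC$. By \eqref{eqn-Puig} we have $\tr\pi(y_{s,\tau})=d(\pi;s,\tau)$. Lemma \ref{Lemma-density} now shows that the forms $d(\,\cdot\,;s,\tau)$ on $\cR_\omega(G)$ are linearly independent. This means that $d_\omega$ is surjective. \qed

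\section{The kernel of the decomposition map}\label{Section-kernel}

We call an unramified character \textit{small} if it takes values in $1+\fp$. Let $\cI(G)\subset\cR(G)$ be the span of the elements
\begin{equation}\label{eqn-generators}
i_P(\sigma\otimes\chi)-i_P(\sigma),
\end{equation}
where $P$ is a parabolic subgroup with Levi factor $M$, the case $P=G$ included, $\sigma$ is an irreducible integral representation of $M$, and $\chi$ is a small character of $M$. We put $\cI_\omega(G)=\cI(G)\cap\cR_\omega(G)$.

\begin{Thm}\label{Thm-kernel}
The kernel of $d_\omega$ is $\cI_\omega(G)$.
\end{Thm}

We write $d=\bigoplus_\omega d_\omega$ and begin with the easier inclusion.

\begin{Lemma}\label{Lemma-families}
Each element \eqref{eqn-generators} lies in a single summand $\cR_\omega(G)$ and is killed by $d$.
\end{Lemma}
\Proof
Put $\Lambda=\cO[M/M^0]$. Let $\cV$ be an $\cO$-model of $\sigma$, and put $V=i_P(\cV\otimes_\cO\Lambda)$, where $M$ acts on $\Lambda$ through the tautological character. Every $V^K$ is free of finite rank over $\Lambda$. The center $\fZ$ acts through a homomorphism to $C[M/M^0]$ and preserves $V$, so this homomorphism takes values in $\Lambda$. Its specializations at $\chi$ and at $1$ are congruent, which proves the first claim. Let $\omega$ be their common reduction.

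Complete $\Lambda$ at the maximal ideal given by the trivial character mod $\fp$. The result is a power series ring $\wh\Lambda$ over $\cO$, and $\fm$ maps into its maximal ideal. So, for $(s,\tau)\in\cP(\omega)$, the idempotent $e_{s,\tau}$ acts on $V^K\otimes_\Lambda\wh\Lambda$ and commutes with $s$. The trace of $\delta_se_{s,\tau}$ is an element of $\wh\Lambda$ that is a sum of roots of unity, so it is a constant power series. By \eqref{eqn-Puig}, its values at $\chi$ and at $1$ are $d(i_P(\sigma\otimes\chi);s,\tau)$ and $d(i_P(\sigma);s,\tau)$. \qed

\medskip
For a Levi subgroup $M$, put $\Gamma_M=\{\lambda(\varpi)\mid\lambda\in X_*(A_M)\}$. This central subgroup embeds into $M/M^0$ with finite index. Let $\sigma$ be an irreducible integral representation of $M$. The group $1+\fp$ is divisible, so there is a small character $\chi$ such that $\Gamma_M$ acts on $\sigma\otimes\chi$ by roots of unity of order prime to $\ell$. These $\chi$ form a coset of the finite group $\Xi_M$ of characters of $M/M^0\Gamma_M$ of $\ell$-power order. We let $\sigma^\natural\in\cR(M)$ be the average of $\sigma\otimes\chi$ over this coset, and we extend $\natural$ linearly to $\cR(M)$.

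By construction, $i_P(\sigma^\natural)-i_P(\sigma)\in\cI(G)$. Let $\cR_{\rm ind}(M)\subset\cR(M)$ be the span of the representations induced from integral representations of proper Levi subgroups of $M$. It is stable under $\natural$, because a representation induced from an irreducible one has a central character and because twisting commutes with induction.

\begin{Lemma}\label{Lemma-vanishing}
Let $\pi\in\cR(G)$ satisfy $d(\pi)=0$, and let $P=MN$ be a parabolic subgroup. Then the character of $(r_P\pi)^\natural$ vanishes, as a distribution, on the open set of elements of $M$ that are compact modulo the center.
\end{Lemma}
\Proof
Let $g$ be such an element. Suppose first that the order of $g$ in $M/M^0\Gamma_M$ is divisible by $\ell$. Then $\eta(g)\neq1$ for some $\eta\in\Xi_M$. Since $(r_P\pi)^\natural$ is invariant under twisting by $\eta$, its character vanishes near $g$.

Otherwise, for some $n$ prime to $\ell$, the element $g^n$ is the product of an element of $\Gamma_M$ and a compact element. So $g=su$ is decomposable, with $s,u\in M$, and $\nu_g$ is central in $M$. Let $J\subset M$ be normalized by $s$ and $u$. For every irreducible integral representation $\sigma$ of $M$ we have
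\begin{equation}\label{eqn-natural}
\tr\sigma^\natural(\delta_ge_J)=\sum_\zeta\zeta\cdot\ttr(u\,|\,\sigma^J_\zeta).
\end{equation}
Indeed, consider a twist $\sigma\otimes\chi$ occurring in $\sigma^\natural$. On it, $s$ acts as it does on $\sigma$. The eigenvalues of $u$ on its $J$-fixed vectors are roots of unity of order prime to $\ell$, and they are congruent to the corresponding eigenvalues on $\sigma^J$.

Choose $b\in\Gamma_M$ such that the groups $M$ and $N^+$ attached to $gb$ in Section \ref{Section-characters} are our $M$ and $N$. After replacing $b$ by a power, we may also assume that $b$ acts by an element of $1+\fp$ on every constituent of $\pi'_N$, for every irreducible $\pi'$ occurring in $\pi$. The element $ub$ is $\ell$-regular. Let $K=K(r)$ be adapted to $gb=s(ub)$, and put $J=K\cap M$.

By \eqref{eqn-natural} and Lemma \ref{Lemma-Jacquet}, the trace of $\delta_ge_J$ on $(r_P\pi)^\natural$ equals
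$$\sum_\zeta\zeta\cdot\ttr\big(ub\,|\,(\pi_N)^J_\zeta\big)=\sum_\zeta\zeta\cdot\ttr\big(e_K\delta_{ub}e_K\,|\,\pi^K_\zeta\big),$$
up to a root of unity that comes from the normalization of $r_P$ and depends only on $u$. Here both sides are extended linearly in $\pi$. The right-hand side is zero by \eqref{eqn-second}.

The same argument applies, with the same $b$ and the same norm, to every $g'\in gJ$ and every $K(t)$ with $t\geq r$. So the character vanishes on $gJ$. \qed

\medskip
The last ingredient is a known fact about complex representations.

\begin{Lemma}\label{Lemma-induced}
Let $\rho\in\cR(M)$. If the character of $\rho$ vanishes on the elements that are compact modulo the center, then $\rho\in\cR_{\rm ind}(M)$.
\end{Lemma}
\Proof
By \cite[\S5.5]{BDK}, there is an operator $\mathbf A=c+\sum_{Q\neq M}c_Q\,i_Qr_Q$ on the Grothendieck group of $M$, with $c\neq0$, that kills all properly induced representations. Here $Q$ runs over the proper standard parabolic subgroups of $M$. It suffices to show that $\mathbf A\rho=0$.

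The maps $i_Q$ and $r_Q$ have adjoints on the cocenters (\cite[\S1.2]{CH}). So for every $f_0\in\cH(M,C)$ there is an $f\in\cH(M,C)$ with $\tr(\mathbf A\rho')(f_0)=\tr\rho'(f)$ for all $\rho'$. The trace of $f$ vanishes on all properly induced representations. By the density theorem, the restriction of $f$ to the cocenter of every proper Levi subgroup is therefore zero. Ciubotaru and He prove that a class with this property is represented by a function supported on the elements that are compact modulo the center (\cite[Theorem A]{CH}). Thus $\tr(\mathbf A\rho)(f_0)=\tr\rho(f)=0$ for all $f_0$, and $\mathbf A\rho=0$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{Thm-kernel}.}\\
By Lemma \ref{Lemma-families}, it remains to show that $\ker(d)\subset\cI(G)$. Let $\cR^j$ be the sum of the spaces $i_P(\cR(M))$ with $\dim A_M\geq j$. Then $\cR^0=\cR(G)$, and $\cR^j=0$ for large $j$. Since $d$ kills $\cI(G)$, it suffices to show that every $\pi\in\cR^j\cap\ker(d)$ lies in $\cR^{j+1}+\cI(G)$.

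The class of $i_P(\sigma)$ depends only on the $G$-conjugacy class of $(M,\sigma)$, by \cite[Lemma 5.4]{BDK}. So we can write
$$\pi\equiv\sum_Mi_P(\sigma_M)\mod\cR^{j+1},\qquad\sigma_M\in\cR(M),$$
where $M$ runs over representatives of the conjugacy classes of Levi subgroups with $\dim A_M=j$, and one $P$ is chosen for each $M$. For each of these $M$, the geometric lemma gives
$$r_P\pi\equiv\sum_{x\in N_G(M)/M}{}^x\sigma_M\mod\cR_{\rm ind}(M).$$
By Lemmas \ref{Lemma-vanishing} and \ref{Lemma-induced}, we have $(r_P\pi)^\natural\in\cR_{\rm ind}(M)$. Hence $\sum_x({}^x\sigma_M)^\natural\in\cR_{\rm ind}(M)$. Applying $i_P$, we find that
$$|N_G(M)/M|\cdot i_P(\sigma_M)\in\cR^{j+1}+\cI(G).$$
This holds for every $M$, so $\pi\in\cR^{j+1}+\cI(G)$. \qed

\section{Counting irreducible representations}\label{Section-counting}

We put $k_G(\omega)=\dim_C\cR_\omega(G)/\cI_\omega(G)$, and we let $l_G(\omega)$ be the number of irreducible $R$-representations of $G$ above $\omega$. Theorems \ref{Thm-exhaustion} and \ref{Thm-kernel} prove \eqref{eqn-main}. In particular,
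\begin{equation}\label{eqn-count}
k_G(\omega)=|\cP(\omega)|=l_G(\omega)+\sum_{s\in S\setminus\{1\}}\#\{\tau\mid\omega_{s,\tau}=\omega\}.
\end{equation}

\begin{Cor}\label{Cor-lifting}
\begin{enumerate}[label=(\alph*)]
\item In the Grothendieck group, every irreducible $R$-representation of $G$ above $\omega$ is a $\bQ$-linear combination of reductions of irreducible integral representations above $\omega$.
\item An element $s\in S$ occurs in no pair of $\cP(\omega)$ if and only if the characters of all irreducible integral representations above $\omega$ vanish on the set of compact elements whose $\ell$-part is conjugate to $s$.
\item We have $l_G(\omega)\leq k_G(\omega)$. Equality holds if and only if all these characters vanish on the compact elements with non-trivial $\ell$-part, for instance if $G$ has no element of order $\ell$. In this case the kernel of reduction mod $\ell$ on $\cR_\omega(G)$ is $\cI_\omega(G)$.
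\end{enumerate}
\end{Cor}
\Proof
Reduction mod $\ell$ is the component $s=1$ of $d_\omega$. It is surjective over $C$ and defined over $\bZ$, which gives (a).

By Lemma \ref{Lemma-conjugation}, the set in (b) is open, and the measures supported on it are spanned by conjugates of the measures $\delta_{su}e_K$ appearing in \eqref{eqn-second-compact}. So the characters vanish there if $s$ occurs in no pair. Conversely, suppose that $(s,\tau)\in\cP(\omega)$. Choose $\pi\in\cR_\omega(G)$ such that $d_\omega(\pi)$ is the basis vector indexed by $(s,\tau)$. Then $\tr\pi(\delta_se_K)=\dim\tau^{K_s}$ by \eqref{eqn-second-compact}, and this is non-zero for small $K$. This proves (b). Part (c) follows from (b), \eqref{eqn-count} and Theorem \ref{Thm-kernel}. \qed

\medskip
When the centralizers are connected, all terms of \eqref{eqn-count} are of the same kind, and we can solve for $l_G$.

\begin{Cor}\label{Cor-recursion}
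Assume that $\ell$ does not divide the order of the absolute Weyl group of $\bG$. Then, for every $s\in S$, the centralizer of $s$ is connected and satisfies the same assumption. Moreover, $\omega_{s,\tau}$ depends only on $s$ and on the infinitesimal character $\omega'$ of $\tau$. Writing $s_*\omega'=\omega_{s,\tau}$, and letting $S_0$ be the finite group of central $\ell$-elements of $G$, we have
$$|S_0|\cdot l_G(\omega)=k_G(\omega)-\sum_{s\in S\setminus S_0}\ \sum_{s_*\omega'=\omega}l_{G_s}(\omega').$$
By induction on the dimension, $l_G(\omega)$ is therefore determined by the maps $s_*$ and the numbers $k_H$, where $H$ runs over $G$ and its iterated centralizers.
\end{Cor}
\Proof
The component group of the centralizer of $s$ is an $\ell$-group and a subquotient of the Weyl group (\cite[II.4]{SS}), so it is trivial. The Weyl group of the centralizer is a subgroup of that of $\bG$.

Let $\tau$ and $\tau'$ be irreducible $R$-representations of $G_s$ above $\omega'$, and let $\eps'$ be the corresponding idempotent for $G_s$. For small $s$-stable $K$, put $A'=\eps'e_{K_s}\cH(G_s,W)e_{K_s}$, and let $Z(A')$ be its center. It acts on $\tau^{K_s}$ and on $\tau'^{K_s}$ through $\omega'$. Let $z\in\fZ$, and let $c\in A'$ be a lift of $\eps'\Br_s(ze_K)$. Then $c$ is central modulo $\ell$. It follows by induction that $c^{\ell^j}$ is central modulo $\ell^{j+1}$.

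Choose generators $a_1,\dots,a_n$ of $A'$ as a $Z(A')$-module. The map $A'\to A'^n$ given by $x\mapsto([x,a_i])_i$ is $Z(A')$-linear and has kernel $Z(A')$. The Artin--Rees lemma, applied to its image, shows that $c^{\ell^j}\in Z(A')+\ell A'$ for large $j$. So $c^{\ell^j}$, and hence $c$, acts by the same scalar on $\tau^{K_s}$ and $\tau'^{K_s}$. Thus $\omega_{s,\tau}=\omega_{s,\tau'}$.

For central $s$, the map $\Br_s$ is reduction mod $\ell$, so $s_*$ is the identity. The formula is now a restatement of \eqref{eqn-count}. \qed

\begin{Rem}
We illustrate \eqref{eqn-count} for $G=\GL_2(F)$. Let $\ell$ be odd, let $\ell^a>1$ be the $\ell$-part of $q+1$, and let $\omega$ be the infinitesimal character of the trivial representation. Three irreducible $R$-representations lie above $\omega$, namely two characters and a cuspidal constituent of a principal series (\cite{Vig96}). There are $(\ell^a-1)/2$ classes of non-trivial $\ell$-elements. The centralizer of each is an unramified elliptic torus, whose trivial character lies above $\omega$ because $\Br_s$ preserves total mass.

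In characteristic zero, these $3+(\ell^a-1)/2$ pairs are matched by one family of unramified principal series, two families of twists of the Steinberg representation, and $(\ell^a-1)/2$ families of depth-zero supercuspidal representations.
\end{Rem}

\begin{thebibliography}{DHKM24}

\bibitem[Ber84]{Ber} J.~Bernstein, \textit{Le ``centre'' de Bernstein} (r\'edig\'e par P.~Deligne), in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, 1--32.

\bibitem[BDK86]{BDK} J.~Bernstein, P.~Deligne and D.~Kazhdan, \textit{Trace Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. \textbf{47} (1986), 180--192.

\bibitem[Bra59]{Bra} R.~Brauer, \textit{Zur Darstellungstheorie der Gruppen endlicher Ordnung II}, Math. Z. \textbf{72} (1959), 25--46.

\bibitem[Cas77]{Cas} W.~Casselman, \textit{Characters and Jacquet modules}, Math. Ann. \textbf{230} (1977), 101--105.

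\bibitem[CH17]{CH17} D.~Ciubotaru and X.~He, \textit{Cocenters and representations of affine Hecke algebras}, J. Eur. Math. Soc. \textbf{19} (2017).

\bibitem[CH21]{CH} D.~Ciubotaru and X.~He, \textit{Cocenters of $p$-adic groups, III: Elliptic and rigid cocenters}, Peking Math. J. \textbf{4} (2021); arXiv:1703.00378.

\bibitem[CGP15]{CGP} B.~Conrad, O.~Gabber and G.~Prasad, \textit{Pseudo-reductive groups}, second edition, Cambridge University Press, 2015.

\bibitem[Con26]{Con} \textit{Construction of supercuspidal representations}, arXiv:2612.48707.

\bibitem[Cot26]{Cot} S.~Cotner, \textit{Modular functoriality for finite groups}, arXiv:2609.17060.

\bibitem[CF26]{CF} S.~Cotner and T.~Feng, \textit{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.

\bibitem[Dat09]{Dat09} J.-F.~Dat, \textit{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu \textbf{8} (2009), 261--333.

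\bibitem[Dat12]{Dat12} J.-F.~Dat, \textit{Un cas simple de correspondance de Jacquet--Langlands modulo $\ell$}, with an appendix by M.-F.~Vign\'eras, Proc. Lond. Math. Soc. \textbf{104} (2012); arXiv:1006.5371.

\bibitem[DF26]{DF} J.-F.~Dat and J.~Fintzen, \textit{Parametrization and reduction to depth zero of $\ov\bZ[\frac1p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.

\bibitem[DHKM24]{DHKM} J.-F.~Dat, D.~Helm, R.~Kurinczuk and G.~Moss, \textit{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. \textbf{37} (2024); arXiv:2203.04929.

\bibitem[Del76]{Del} P.~Deligne, \textit{Le support du caract\`ere d'une repr\'esentation supercuspidale}, C. R. Acad. Sci. Paris \textbf{283} (1976), 155--157.

\bibitem[Dro26]{Dro} J.~Droschl, \textit{Lifting banal representations of classical groups}, arXiv:2604.07516.

\bibitem[Fen24]{Fen} T.~Feng, \textit{Smith theory and cyclic base change functoriality}, Forum Math. Pi \textbf{12} (2024).

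\bibitem[Fin22]{Fin} J.~Fintzen, \textit{Tame cuspidal representations in non-defining characteristics}, Michigan Math. J. \textbf{72} (2022), 331--342.

\bibitem[Gre62]{Gre} J.~A.~Green, \textit{Blocks of modular representations}, Math. Z. \textbf{79} (1962), 100--115.

\bibitem[He19]{He19} X.~He, \textit{Cocenters of $p$-adic groups, II: Induction map}, Adv. Math. \textbf{345} (2019).

\bibitem[He26]{He26} X.~He, \textit{Modular representations of reductive $p$-adic groups and the kernel of the trace map}, arXiv:2611.16847.

\bibitem[HL17]{HL} G.~Henniart and B.~Lemaire, \textit{Repr\'esentations des espaces tordus sur un groupe r\'eductif connexe $p$-adique}, Ast\'erisque \textbf{386} (2017).

\bibitem[Kaz86]{Kaz} D.~Kazhdan, \textit{Cuspidal geometry of $p$-adic groups}, J. Analyse Math. \textbf{47} (1986), 1--36.

\bibitem[MS14]{MS} A.~M\'inguez and V.~S\'echerre, \textit{Repr\'esentations lisses modulo $\ell$ de $\GL_m(D)$}, Duke Math. J. \textbf{163} (2014), 795--887.

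\bibitem[Pui81]{Pui} L.~Puig, \textit{Pointed groups and construction of characters}, Math. Z. \textbf{176} (1981), 265--292.

\bibitem[SS70]{SS} T.~A.~Springer and R.~Steinberg, \textit{Conjugacy classes}, in: Seminar on Algebraic Groups and Related Finite Groups, Lecture Notes in Math. \textbf{131}, Springer, 1970.

\bibitem[TV16]{TV} D.~Treumann and A.~Venkatesh, \textit{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. \textbf{183} (2016), 177--228.

\bibitem[Tsa25]{Tsa} C.-C.~Tsai, \textit{Local characters of mod-$\ell$ representations of a $p$-adic reductive group}, arXiv:2510.20509.

\bibitem[Vig96]{Vig96} M.-F.~Vign\'eras, \textit{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$}, Progress in Mathematics \textbf{137}, Birkh\"auser, 1996.

\bibitem[Vig98]{Vig98} M.-F.~Vign\'eras, \textit{Induced $R$-representations of $p$-adic reductive groups}, Selecta Math. \textbf{4} (1998), 549--623.

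\end{thebibliography}

\end{document}
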